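# Every smooth intersection of a quadric and a cubic in $\mathbb P^5$ is birationally rigid

Claude

*Autonomous unpublished manuscript*

**Abstract.** Iskovskikh and Pukhlikov proved that a general intersection of a quadric and a cubic in $\mathbb P^5$ is birationally rigid. We prove this for every smooth such threefold and find generators of its birational automorphism group. On special threefolds a new kind of involution appears, centred at a point. This completes the classification of smooth birationally rigid Fano threefolds.

## 1. Introduction

We work over $\mathbb C$. A Fano variety of Picard rank one is *birationally rigid* if every Mori fibre space birational to it is isomorphic to it. Throughout, $X=\{Q=T=0\}\subset\mathbb P^5$ is a smooth intersection of a quadric and a cubic.

**Previous results.** Iskovskikh [Is] studied $\operatorname{Bir}(X)$, and Pukhlikov [Pu] repaired a gap in his argument. The outcome [IP, Chapter 3] is that a *general* $X$ is birationally rigid. The generality conditions concern the rank of $Q$, the normal bundles of lines, and plane sections made of three concurrent lines; compare [CG, §2]. The recent paper [CMS, §1.1] still records rigidity only for general $X$. Brockhof, Galindo, Katzarkov and Muniz Martins [BGKM] have just proved, using atomic decompositions, that every smooth $X$ is non-rational. That does not determine the Mori fibre spaces birational to $X$.

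Call $P\in X$ *special* if the second fundamental form of $X$ at $P$ is a pencil $\langle \ell\ell_1,\ell\ell_2\rangle$, with $\ell,\ell_1,\ell_2$ linear, and the tangent line $\{\ell_1=\ell_2=0\}$ lies on $X$. Typically this means that four lines of $X$ pass through $P$, three of them coplanar.

**Theorem.** *Every smooth $X$ is birationally rigid. The group $\operatorname{Bir}(X)$ is generated by $\operatorname{Aut}(X)$ and by involutions $\iota_Z$, where $Z$ is a line, a smooth conic whose plane lies in $Q$, or a special point.*

The involutions at special points are new. They show that points can be maximal centres, which does not happen on a general $X$.

Only three families of smooth Fano threefolds contain birationally rigid members, and all smooth members of the other two are known to be rigid [CMS, §1.1]. Hence:

**Corollary.** *A smooth Fano threefold $V$ is birationally rigid if and only if $\operatorname{Pic}V=\mathbb ZK_V$ and $(-K_V)^3\le6$.*

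**Method.** Our strategy resembles that of Cheltsov, Krylov and Ma'u [CKM, §§6–7] for cubic threefolds with a group action. They confine the problem to a few curves of low degree. They then use a nef class on a blow-up, or restrict to a possibly singular K3 surface from a distinguished pencil. Their pencil is singled out by the group. Ours is singled out by the maximal centre: it is the pencil of tangent hyperplane sections. We use ideas from [IP, CG], test classes as in [CPR], a tower of blow-ups modelled on Reid's pagoda, and the convexity trick familiar from log canonical thresholds.

## 2. Preliminaries

Put $H=-K_X$. Every surface in $X$ has degree divisible by $6$. Hyperplane sections are integral and have isolated singularities. The quadric $Q$ is smooth along $X$, so it has rank at least $5$. The conormal bundle $N_L^*$ of a line is $\mathcal O\oplus\mathcal O(1)$ or $\mathcal O(-1)\oplus\mathcal O(2)$. On surfaces we use Mumford's intersection numbers, after normalizing if necessary. Tildes denote strict transforms.

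Given $P\in X$, choose coordinates and equations so that $P$ is the coordinate point of $x_0$ and
$$Q=x_0y_1+q+y_2h,\qquad T=x_0^2y_2+x_0(r+y_2h')+g. \tag{2.1}$$
Here $q\ne0$ and $r$ are quadratic forms in $x_1,x_2,x_3$; the forms $h,h'$ are linear in $x_1,x_2,x_3,y_2$; and $g$ is a cubic not involving $x_0$. Put $g_0=g|_{y_1=y_2=0}$.

Let $\mathcal P=\langle y_1,y_2\rangle$ be the pencil of hyperplane sections singular at $P$, and $B$ its base curve. Lines through $P$ are parametrized by
$$\Lambda=\{q=r=g_0=0\}\subset\mathbb P^2 .$$

**Lemma 2.1.**
1. *$\Lambda$ is finite, and at each of its points one of $q,r,g_0$ has nonzero differential.*
2. *An irreducible curve $\gamma\subset X$ other than a line has $\operatorname{mult}_P\gamma\le\frac23\deg\gamma$.*

*Proof.* (1) The threefold contains no plane or quadric cone, so $\Lambda$ is finite. If all three differentials vanish, then $dQ,dT\in\langle dy_1,dy_2\rangle$ along the corresponding line. Their determinant is a cubic form on that line, and $X$ is singular at its zeros.

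(2) The quadrics $x_iy_j$ $(i\ge1)$, $y_iy_j$ and $x_0y_2+r$ vanish on $X$ to order at least $3$ at $P$. Their base curves are the lines through $P$. ∎

**Lemma 2.2.** *Let $N$ be an effective divisor on a normal projective surface, with $N\cdot\gamma\le0$ for all its components $\gamma$. Then no big effective divisor is supported on $\operatorname{Supp}N$.*

*Proof.* The intersection form of the components is negative semidefinite, as in Zariski's lemma. The positive part of a big divisor has positive square. ∎

For a plane $\Pi$, let $\Gamma=\sum k_\gamma\gamma$ be the divisorial part of $\Pi\cap X$ in $\Pi$, and let $\mathcal N$ be the net of hyperplanes through $\Pi$.

**Lemma 2.3.** *Let $S\in\mathcal N$ be general and $N=\sum t_\gamma k_\gamma\gamma$. List each $t_\gamma$ exactly $k_\gamma\deg\gamma$ times, and add zeros to obtain three numbers $t_1,t_2,t_3$. Then on $S$,*
$$H\cdot N=\sum t_i,\qquad N^2=\Big(\sum t_i\Big)^2-3\sum t_i^2 .$$

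*Proof.* No tangent space of $X$ lies in $\Pi$, so $S$ is smooth at any prescribed finite set. Thus distinct components satisfy $\gamma\cdot\gamma'=\deg\gamma\deg\gamma'$. Away from finitely many points, $\mathcal N$ generates the twisted conormal bundle of $\Gamma$, which has rank two. Hence $\Gamma$ is Cartier on $S$. Adjunction gives $\Gamma\cdot\gamma=(\deg\Gamma-3)\deg\gamma$, and the formula follows. ∎

## 3. The involutions

**Proposition 3.1.** *Let $Z$ be as in the Theorem, and let $Y\to X$ be its blow-up, with exceptional divisor $E$. There is a non-regular birational involution $\iota_Z$ of $X$ that is an isomorphism in codimension one on $Y$.*

*Proof.* The first two constructions are classical. Both use the fact that birational maps of relative minimal models are isomorphisms in codimension one [KM, 3.52].

*Lines.* The system $|-K_Y|$ defines a morphism $Y\to\mathbb P^3$ of degree two. Take its Galois involution.

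*Conics.* The plane of $Z$ cuts out $Z$ and a line. Blowing up that line on $Y$ gives an anticanonical elliptic fibration over $\mathbb P^2$. Its fibres lie in planes contained in $Q$, and the new exceptional divisor is a rational section. Take inversion with respect to this section.

*Points.* Suppose first only that $q=\ell x_2$ and $r=\ell x_3$. Then $\ell\nmid g_0$, because $\Lambda$ is finite. Substitute
$$y_1=t,\qquad y_2=\lambda t,\qquad x_3=\lambda x_2+\mu t .$$
The equation $Q=0$ gives $x_0=-(\ell x_2+\lambda th)/t$, and $T=0$ becomes
$$\Phi=g-(\ell x_2+\lambda th)(\mu\ell+\lambda h'-\lambda^2h)=0. \tag{3.1}$$
This is a family of plane cubics $\mathcal C\subset\mathbb P^2_{x_1,x_2,t}\times\mathbb A^2_{\lambda,\mu}$, with $\mathcal C\setminus\{t=0\}\cong X\setminus\{y_1=0\}$. No fibre is the whole plane, since no surface of $X$ lies in a $\mathbb P^3$.

Now let $P$ be special, so that $L=\{x_2=x_3=y_1=y_2=0\}\subset X$. Then $o=(1:0:0)$ is a section of $\mathcal C$.

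**(a) Only finitely many fibres are singular at $o$.** Write
$$g=x_1^2(g_2x_2+g_3x_3+g_4y_1+g_5y_2)+\cdots .$$
Let $\ell_0,h_0,h_0'$ be the coefficients of $x_1$ in $\ell,h,h'$, scaled so that $\ell_0\in\{0,1\}$. With $A=\mu\ell_0+\lambda h_0'-\lambda^2h_0$, the linear part of $\Phi$ at $o$ is
$$(g_2+\lambda g_3-\ell_0A)\,x_2+(\mu g_3+g_4+\lambda g_5-\lambda h_0A)\,t .$$
If $\ell_0=0$, then $(g_2,g_3)\ne0$ by Lemma 2.1, and the claim follows. If $\ell_0=1$, eliminating $\mu$ gives
$$(g_4+g_2g_3)+\lambda(g_5+g_3^2-h_0'g_3-h_0g_2)=0 .$$
If this held identically, we would have $dT=g_2\,dQ$ at the point $(x_0:x_1)=(-g_3:1)$ of $L$, contrary to smoothness.

**(b) The boundary.** We have $\Phi|_{t=0}=x_2(\Psi-\mu\ell^2)$, with $\Psi$ independent of $\mu$. The second factor is irreducible, because $\ell\nmid g_0$ and because $(g_2,g_3)\neq0$ when $\ell_0=0$. On its zero set $x_0$ has a pole and $(x_1:x_2:x_3)$ is birational, so this divisor is $E$. Thus $\{t=0\}$ consists of $o$ and the bisection $E$.

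On $\{t=0\}$ we have $\partial_\mu\Phi=-\ell^2x_2$. For general $\lambda$, this vanishes on $\mathcal C$ only at $o$. Hence $\mathcal C$ is regular over the generic point of $\mathbb A^2$, and over the generic point of each curve on which $\lambda$ is nonconstant. Let $\iota_P$ be inversion on the smooth generic fibre, with origin $o$.

**(c) Divisors over curves of $\mathbb A^2$.** Over the generic point of a curve on which $\lambda$ is nonconstant, $\mathcal C$ is the minimal regular model. Over the generic point of $\{\lambda=\lambda_0\}$, the fibre is integral because $X\cap\{y_2=\lambda_0y_1\}$ is integral. It is also smooth at $o$, so there $\mathcal C$ is a Weierstrass model. In both cases $\iota_P$ extends to an automorphism. Therefore $\iota_P$ permutes the prime divisors of $Y$ other than $S_\infty=\{y_1=0\}$.

**(d) The divisor $S_\infty$.** The function $\mu'=-\mu/\lambda^2$ restricts to $x_2/y_2$ on $S_\infty$. Its fibres are the cubics in the planes
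$$\{y_1=0,\ x_2=\mu'y_2,\ h=-\mu'\ell\}.$$
The general one is smooth at $P$. Another base point can occur only if $Q$ is a cone. It is then a simple zero of $T$ on the tangent line joining $P$ to the vertex, so the cubic is smooth there too. By Bertini, the general cubic is smooth. Thus $S_\infty$ is the good reduction of the generic fibre at $1/\lambda=0$. Good reduction is unique, so $\iota_P$ preserves $S_\infty$.

*Non-regularity.* Each $\iota_Z$ fixes a surface of $X$ pointwise. For a line, the branch surface is a sextic, while the image of $E$ has degree at most $3$. In the other cases a general fibre has three points of order two, while $E$ is a bisection.

So a regular $\iota_Z$ would be a reflection of $\mathbb P^5$. Its centre would lie in the span of every general fibre. Hence it would lie on the line $Z$, in a plane of $Q$, or on $L$, respectively. In each case it lies on $Q$.

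Choose $Q$ and $T$ semi-invariant. Being irreducible, both are even in the reflected coordinate. So $T$ vanishes at the centre, and $Q$ is singular there. This contradicts the smoothness of $X$. ∎

Since $\iota_Z$ is not regular, it acts nontrivially on the rank two group $\operatorname{Pic}Y$. It fixes $K_Y$, so $E+\iota_Z^*E\equiv-kK_Y$ with $k>0$. Consequently
$$\iota_Z^*(-nK_Y-\delta E)\equiv-(n-k\delta)K_Y+\delta E. \tag{3.2}$$

**Example.** Take $Q=x_0y_1+x_1x_2+x_3y_2$ and $T=x_0^2y_2+x_0x_1x_3+g$, with $g$ general among cubics without the term $x_1^3$. Then $X$ is smooth, by Bertini off $L$ and by inspection along $L$, and $P$ is special. By (3.2), the transform of $|H|$ under $\iota_P$ has some degree $n$ and multiplicity $2n+2$ at $P$.

## 4. Maximal singularities, and the exclusion of curves

Let $\chi$ be a birational map from $X$ to a Mori fibre space, not an isomorphism. Let $\mathcal M\subset|nH|$ be the transform of a very ample complete linear system.

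By the Noether–Fano inequality [Co, 4.2], $(X,\frac1n\mathcal M)$ is not canonical. Let $c<1$ be its canonical threshold, and put $D=\frac cn\mathcal M$. We also write $D$ for a general member, scaled by $c/n$. Then
$$D\sim_{\mathbb Q}cH,\qquad c<1,\qquad \operatorname{mult}_\gamma D\le1\ \text{ for every curve }\gamma\subset X. \tag{4.1}$$

By [Co, 2.10], there is an extremal divisorial contraction $Y\to X$, with $Y$ terminal, that is crepant for $(X,D)$. Let $E$ be its exceptional divisor. There are two possibilities.

- The centre is a curve $C$, and $\operatorname{mult}_CD=1$.
- The centre is a point $P$. By Kawakita [Ka], $Y\to X$ is a weighted blow-up with weights $(1,a,b)$ in local coordinates $x,y,z$, where $a\le b$ are coprime. The valuation $v=\operatorname{ord}_E$ satisfies $v(D)=s:=a+b$.

**Proposition 4.1.** *The divisor $E$ is the exceptional divisor of the ordinary blow-up of a line, of a smooth conic whose plane lies in $Q$, or of a special point.*

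This implies the Theorem. Indeed, the strict transform of $\mathcal M$ has class $-nK_Y-\delta E$ with $\delta>0$. By (3.2), replacing $\chi$ by $\chi\circ\iota_Z$ lowers $n$. After finitely many steps we reach an isomorphism.

The rest of the paper proves Proposition 4.1. Suppose first that the centre is a curve $C$, not of the listed types. Then $\deg C\le H\cdot D^2<6$.

**Plane curves.** The curve is a cubic, or a conic whose plane is not in $Q$. In both cases $\Gamma=C$. By Lemma 2.3, the mobile part of $D|_S$ has square $6c^2-6c$ or $6c^2-4c-2$. Both are negative, which is impossible.

**Curves spanning a $\mathbb P^3$.** The quadric $Q_0=Q\cap\mathbb P^3$ is irreducible. Let $S$ be cut by a general hyperplane through $\mathbb P^3$, and put $B_0=X\cap\mathbb P^3$.

Every component $\gamma\ne C$ of $B_0$ has $C\cdot\gamma\ge\deg\gamma$ on $S$. Indeed, on the minimal resolution of $Q_0$ the class $\tilde C-H$ is nef, so $\tilde C\cdot\tilde\gamma\ge\deg\gamma$ there. The surface $S$ is smooth at those points of $C\cap\gamma$ where $Q_0$ is smooth. At a vertex of $Q_0$ it is smooth or has an ordinary node. So the bound carries over to $S$.

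If $B_0$ is generically reduced along $C$, the divisor
$$B_0-C\equiv(D|_S-C)+(1-c)H$$
is big and nonpositive on its components. This contradicts Lemma 2.2.

Otherwise $B_0=2C$, with $C$ a twisted cubic. At each point of $C$, some member of the pencil is smooth. So on the blow-up of $C$ the pencil has a single base curve. It is big on $\tilde S$, but has square $(H-E)^3=-2$. This again contradicts Lemma 2.2.

**The remaining curves.** These are rational normal quartics, and quintics of arithmetic genus at most one spanning at least a $\mathbb P^4$. By [GLP], they are cut out scheme-theoretically in degree $k=2$ and $k=3$, respectively. Their singularities are planar, so a general $S\in|kH|$ through $C$ is smooth. On $S$ the class $cH-C$ is mobile, so $H-C$ is ample. But adjunction gives
$$(H-C)^2=6k-(k+1)\deg C+2p_a(C)-2\le-2 .$$

From now on the centre is a point $P$, and we use the equations (2.1).

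## 5. The ordinary blow-up of a point

Let $u$ be a monomial valuation with positive rational weights in local coordinates $z_i$ at $P$. Let $E_u$ be the exceptional divisor of its weighted blow-up, normalized so that a surface $S$ pulls back to $\tilde S+u(S)E_u$. For a curve $\gamma$, put $e_u(\gamma)=E_u\cdot\tilde\gamma$. This is the sum of $\min_i(\operatorname{ord}z_i/u(z_i))$ over the branches of $\gamma$ at $P$. We extend $e_u$ additively to cycles and write $e=e_v$.

**Lemma 5.1.** *Suppose that $S,S'\in\mathcal P$ have coprime $u$-initial forms and that $u(S')\le u(D)$. Then some component $\gamma$ of $B$ has $\deg\gamma>u(S')\,e_u(\gamma)$.*

*Proof.* By coprimality, $\tilde S'|_{\tilde S}$ is the strict transform of $B$. It is big, because
$$\tilde S'\equiv\tilde D+(1-c)H+(u(D)-u(S'))E_u .$$
Apply Lemma 2.2. ∎

Assume in this section that $a=b=1$, so $\operatorname{mult}_PD=2$. We show that $P$ is special.

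**The case $r=\lambda q$.** The initial form of $y_1$ is $-q$, and that of $y_2-\lambda y_1$ is congruent to $-g_0$ modulo $q$. They are coprime, and $B$ consists of lines through $P$. This contradicts Lemma 5.1.

**The case $q=\ell x_2$, $r=\ell x_3$, with $P$ not special.** Now $g_0(1,0,0)\neq0$. So a general cubic (3.1) meets $\{t=0\}$ only where $\ell x_2\ne0$. Its image in $X$ has degree $6$ and multiplicity $3$ at $P$. These curves cover $X$, so $6c\ge6$, a contradiction.

**The case of coprime $q,r$.** The blow-up at $P$ of the embedded tangent space is a $\mathbb P^1$-bundle over $\mathbb P^2$, with fibre coordinates $(x_0:\varepsilon)$. In this bundle, the base scheme of $|H-2E|$ is
$$B_Y=\{q=x_0r+\varepsilon g_0=0\}.$$
It consists of the fibres $L$ over the points of $\Lambda$, and one section $R$ over each component $\bar R$ of the conic $\{q=0\}$.

Let $k_L$ and $j_{L,R}$ be the lengths of $\Lambda$ and of $\Lambda\cap\bar R$ at the point $[L]$. Put $j_R=\sum_Lj_{L,R}$ and $d_R=\deg\bar R$. The section $R$ is given by $(x_0:\varepsilon)=(-g_0:r)$, so
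$$H\cdot R=3d_R-j_R,\qquad E\cdot R=2d_R-j_R\ge0 .$$
The multiplicity $m_R$ of $R$ in $B_Y$ is that of $\bar R$ in the conic. The multiplicity $m_L$ of $L$ is the colength of $(q,r+\tau g_0)$ at $[L]$, for general $\tau$. Hence
$$m_L=\sum_Rm_Rj_{L,R}\ge k_L .$$

Let $G\subset B_Y$ be the preimage of the scheme $\Lambda$. By Lemma 2.1, it is a local complete intersection in $Y$. Its ideal is locally generated by the two equations of $B_Y$ and one more element. So at any prescribed point, a general $S\in|H-2E|$ gives a minimal generator of this ideal.

In particular, $G$ is Cartier on $S$ at the points $L\cap R$. This gives $k_L\,L\cdot R=j_{L,R}$. From $B_Y\cdot L=-1$ we then get $L^2=-1/m_L-1/k_L$.

The divisor $N=2B_Y-G$ is effective, has the same support as $B_Y$, and satisfies
$$N\cdot R=j_R-2d_R\le0,\qquad N\cdot L=k_L/m_L-1\le0 .$$
But $B_Y\equiv\tilde D|_S+(1-c)H$ is big. This contradicts Lemma 2.2.

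## 6. Weighted blow-ups force three concurrent lines

It remains to exclude $b\ge2$. Let $\Pi$ be the plane through $P$ tangent to $\{z=0\}$, with $\Gamma$ and $\mathcal N$ as in §2.

**Proposition 6.1.** *The weights are $(1,1,2)$, $(1,1,3)$ or $(1,2,3)$, and $\Gamma$ is a cubic with a triple point at $P$. For weights $(1,2,3)$, we may take $\{y=z=0\}$ to be a multiple line of $\Gamma$.*

### 6.1. Bounding the weights

Put $\kappa=s^2/(ab)>4$. For general members $D_1,D_2$, the cycle $D_1\cdot D_2$ has degree less than $6$, and $e(D_1\cdot D_2)\ge\kappa$. Since $e\le\operatorname{mult}_P$, Lemma 2.1 gives a line $L$ with
$$1\ge e(L)>\kappa/6>2/3. \tag{6.1}$$
If $a=1$, this gives $b\le3$.

Suppose $a\ge2$. Then $x$ is a parameter on $L$, and $e(L)\in\frac1a\mathbb Z\cup\frac1b\mathbb Z$. Put $m=\operatorname{mult}_LD\le1$. Below, orders and exponents for a member of $\mathcal M$ are scaled by $c/n$.

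The order $m$ derivatives in $y,z$ of the equation of $D$ form a nonzero section of $\operatorname{Sym}^mN_L^*\otimes\mathcal O(c)$. This section vanishes at $P$ to order at most $2m+c<3$. On the other hand, each derivative has weight at least $s-bm\ge a$. Hence $a\,e(L)<3$.

Together with (6.1), this excludes $a\ge5$. For $a=4$ it gives $b\in\{5,7\}$, and no admissible value of $e(L)$ lies strictly between $\kappa/6$ and $3/4$.

Let $a=3$. Then $\operatorname{ord}_Ly\ge3$ and $e(L)=j/b$, where $j=\operatorname{ord}_Lz$ satisfies $3\le j<b$. We may assume that $y=0$ and $z=x^j+\cdots$ on $L$.

Let $\omega$ be the order of $D$ for the weights $(1,3,j)$. The initial form lies in $(y,z-x^j)^m$. If $\omega<s$, it is also divisible by $z^{(s-\omega)/(b-j)}$, because $v(D)=s$. So in every case
$$\omega\ge3m+\frac{j(s-\omega)}{b-j}.$$
The derivatives above therefore vanish on $L$ to order at least
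$$\omega-jm\ \ge\ \frac{js+3m(b-j)}b-jm\ \ge\ 3,$$
a contradiction.

Finally, for $a=2$ we have $\kappa/6-(b-1)/b=(b-4)^2/(12b)>0$. Hence $e(L)=1$, and we may assume $L=\{y=z=0\}$.

### 6.2. The case $a=1$

Suppose $\operatorname{mult}_P\Gamma\le2$. For general $S\in\mathcal N$, write $D|_S=N+\Delta$, with $N$ supported on $\Gamma$ and $\Delta$ mobile. Order the numbers of Lemma 2.3 so that $\operatorname{mult}_PN\le A:=t_1+t_2$. Since $t_1^2+t_2^2\ge A^2/2$,
$$0\le\Delta^2\le6c^2-3cA+c(A-2t_3)-\tfrac12(A-2t_3)^2\le\tfrac{13}2c^2-3cA .$$
Thus $A<13/6$ and $\Delta^2<\frac{13}2-3A$.

Put $t=v(S)$, so that $2\le t\le b$. We have $e(\Delta)\ge st/b-A>0$ and $(E|_{\tilde S})^2=-t/b$. The exceptional curves are negative definite, and $\tilde\Delta^2\ge0$. So the Cauchy–Schwarz inequality gives
$$\Delta^2\ge\frac bt\Big(\frac{st}b-A\Big)^2 .$$
The right side is $(3-A)^2$, $\frac32(\frac83-A)^2$ or $(4-A)^2$. Each is at least $\frac{13}2-3A$, a contradiction.

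### 6.3. The case $a=2$

**A tower of blow-ups.** The curve $L_0=\tilde L$ lies in the smooth locus of $Y$. Its conormal bundle has degree $s+1$ and satisfies
$$N_L^*(2P)\subset N_{L_0}^*\subset N_L^*(bP). \tag{6.2}$$
In particular, both of its summands have degree at least $1$.

Suppose a smooth rational curve $C$ has conormal bundle $\mathcal O(p)\oplus\mathcal O(p')$, with $p\le p'$. An effective divisor $A$ of multiplicity $m$ along $C$ then satisfies $A\cdot C+mp'\ge0$. Since $\tilde D\cdot L_0=c-s$ and $m\le1$, we get
$$N_{L_0}^*=\mathcal O(1)\oplus\mathcal O(s).$$

Blow up $L_0$, let $L_1$ be the negative section of the exceptional divisor, and repeat. For $1\le i\le s-1$, the conormal bundle of $L_i$ is an extension of $\mathcal O(s-i)$ by $\mathcal O(1)$. The transform of $D$ has multiplicity at most $1$ along $L_i$, and degree at most $c-s+i$ on it. So the same inequality forces the extension to split. In particular, each new centre is disjoint from the earlier exceptional divisors. Blowing up $L_{s-1}$ gives the divisor $\mathbb P^1\times\mathbb P^1$.

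Let $w$ be the valuation of this last divisor. Near each point of $L_0$ it has weights $(0,1,s)$ in suitable analytic coordinates $(\xi,\eta,\zeta)$, where $d\zeta$ generates $\mathcal O(s)$. Let $Y'\to Y$ be this weighted blow-up, with exceptional divisor $G$. The horizontal rulings $\sigma$ cover $G$ and satisfy $G\cdot\sigma=-1$. Therefore
$$w(A)\ge-A\cdot L_0\quad\text{for every effective divisor }A\text{ on }Y. \tag{6.3}$$

**We have $b=3$.** By (6.2), $N_L^*=\mathcal O(-1)\oplus\mathcal O(2)$, and $\mathcal O(2)$ is generated at $P$ by $dz+x^{b-2}\beta(x)\,dy$ for some function $\beta$.

Consider the linear forms vanishing on $L$ whose differentials lie in this summand. They form a three-dimensional space, which is $\mathcal N$. Hence $L$ has multiplicity $k\in\{2,3\}$ in $\Gamma$, and the members of $\mathcal N$ lie in the ideal $(z,x^{b-2}y,y^2)$. For general $S\in\mathcal N$, (6.3) gives
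$$v(S)-1\le w(\tilde S)\le k\le3 .$$

If $b\ge5$, this forces $v(S)=4$ and $w(\tilde S)=3$. But then the $v$-initial form of $S$ is $y^2$. On $E$, the curve $\{y=0\}$ is transversal to $\{\zeta=0\}$, so restriction to $E$ gives $w(\tilde S)\le2$. Hence $b=3$ and $s=5$.

**A test class.** Suppose that $\Gamma$ has no triple point at $P$. Then $\Gamma=2L$, or $\Gamma=2L+M$ for a line $M\not\ni P$. So $w(\tilde S)=2$, and the strict transform of $\mathcal N$ on $Y'$ has class
$$\Theta=H-3E-2G .$$

We claim that $\Theta$ is nef. Since $\Theta\cdot\sigma=0$, it is nef on $G$, and the transform of $S$ contains no fibre of $G\to L_0$. So at every point of $L_0$, the equation of $\tilde S$ contains $\eta^2$ with a unit coefficient.

The only possible base curves outside $G$ are $M$ and $\tilde S\cap E$. Their degrees against $H-3E$ are $1$ and $3/2$. Each meets $L_0$ once, transversally, and lies on $\tilde S$. Hence $\zeta$ has order at most $2$ on each, and each has $G$-degree at most $2/5$. Thus $\Theta$ is nef.

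We have $G^3=2/5$, and $A\cdot G^2=-\frac15A\cdot L_0$ for divisors $A$ pulled back from $Y$. With $\rho=w(\tilde D)$, mobility gives
$$0\le(\tilde D-\rho G)^2\cdot\Theta=6c^2-\tfrac{25}2+\tfrac25\big(2\rho(5-c)-\rho^2\big)\le6c^2-\tfrac{25}2+\tfrac25(5-c)^2 .$$
The last expression is negative for $0\le c\le1$. This contradiction proves Proposition 6.1. ∎

## 7. Three concurrent lines

Now $\Pi\subset Q$. Take $(x,y,z)=(x_1,x_2,x_3)$ in (2.1), with $\Pi=\{z=y_1=y_2=0\}$. A bar denotes restriction to $\Pi$. Then
$$q=z\ell,\qquad r=z\ell',\qquad \Gamma=\{\bar g(x,y)=0\}.$$
For a line $L\subset\Gamma$, the smoothness of $Q$ along $L$ and Lemma 2.1 give two facts.

- **(S1)** If $\bar\ell(L)=0$, then $\bar h(L)\ne0$.
- **(S2)** If $L=\{y=0\}$ is multiple and $\bar\ell(L)=\bar\ell'(L)=0$, then $x^2z$ occurs in $g$.

Let $W\to X$ be the blow-up with weights $(1,1,2)$, let $F$ be its exceptional divisor, and put $\nu=\operatorname{ord}_FD$.

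The planes $\{y_1=0,\ z=\mu y_2,\ h=-\mu\ell\}$ cut out a moving family of cubics on $X$. These are smooth at $P$, and $z$ vanishes on them to order at least $3$. Hence
$$\nu\le3c<3 .$$
This excludes the weights $(1,1,2)$. Two types of valuation remain.

- **Type I** ($s=4$). The weights are $(1,1,3)$ in $x,y,z+\phi$, where $\phi(x,y)$ is a quadratic form. The same cubics show that $\phi\ne0$. The transform $D_W$ has multiplicity $4-\nu$ along $R=\{z+\phi=0\}\subset F$.
- **Type II** ($s=5$). The weights are $(1,2,3)$ in $x,y,z$, and $y^2\mid\bar g$. The transform $D_W$ has multiplicity $5-\nu$ at the point $p$ where the multiple line meets $F$.

### Case 1: $\bar\ell\ne0$ and $\Gamma$ is not a triple line

Choose $L\subset\Gamma$ with $\bar\ell(L)\ne0$. Its multiplicity is $k\le2$. In coordinates where $L=\{y=0\}$, use the chart $x,\ \eta=y/x,\ \zeta=z/x^2$ at the point $p_L=\tilde L\cap F$.

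On $W$, the pencil $\mathcal P$ has class $H-3F$. Near $\tilde L$ its base scheme is $\tilde\Gamma$, whose ideal at $p_L$ is $(\zeta,\eta^k)$. So a general member $\tilde S$ is smooth at $p_L$, and on it $\zeta\in(\eta^k)$ and $k\tilde L^2=-2$.

Write $D_W|_{\tilde S}=\alpha\tilde L+\Delta$, with $\tilde L\not\subset\Delta$. Then $\alpha$ is the order of $D_W$ for the weights $(0,1,k)$. Using (4.1), we get
$$\alpha\le k,\qquad 0\le\Delta\cdot\tilde L=c-\nu+2\alpha/k. \tag{7.1}$$
Also, $D_W|_F$ has order at least $\alpha$ at $p_L$ for the weights $(1,k)$. There are four possibilities.

*Type I with $y^k\mid\phi$.* On $\tilde S$, the ideal of $R$ lies in $(x,\eta^k)$. So $\Delta\cdot\tilde L\ge4-\nu-\alpha/k$. Then $3\alpha/k\ge4-c>3$, contrary to (7.1).

*Type I with $y^k\nmid\phi$.* Write $D_W|_F=(4-\nu)R+R'$, where $R'$ has degree $3\nu-8$. For the weights $(1,k)$, the order of $R$ is at most $k-1$, and that of $R'$ is at most its degree. Hence
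$$\tfrac k2(\nu-c)\le\alpha\le(k-1)(4-\nu)+3\nu-8 .$$
For both $k=1$ and $k=2$, this gives $\nu>3$.

*Type II with $k=2$.* Here $p_L=p$, so $\Delta\cdot\tilde L\ge5-\nu-\alpha$. Then $2\alpha\ge5-c>4$, contrary to (7.1).

*Type II with $k=1$.* Intersect $D_W|_F$ with a general curve of degree $2$ through $p$ and $p_L$. This gives $\nu\ge(5-\nu)+\frac12(\nu-c)$, so $\nu>3$.

Each possibility is contradictory.

### Two preparations

**If $\bar g=y^3$ in Type I, then $\phi$ is a multiple of $y^2$.** Otherwise we may assume $x\mid\phi$. On a general $S\in\mathcal N$, write $D|_S=\alpha L+\Delta$ with $\Delta$ mobile. Lemma 2.3 gives $0\le\Delta^2=6c^2-2c\alpha$. Thus $\alpha<3$ and $\Delta^2<6-2\alpha$.

For the weights $(2,1)$ on $(x,y)$, the system $\Delta$ has order at least $4-\alpha$. So $\Delta^2\ge\frac12(4-\alpha)^2\ge6-2\alpha$, a contradiction.

**Lemma 7.1 (convexity).** *Let $S\in\mathcal P$ and $\tau>0$. Suppose that $w(B)\le\tau\le w(D|_S)$ for all $w$ in a nonempty set of valuations of $S$. Then there is an effective $D_0\sim_{\mathbb Q}H$ on $S$ that omits some component $\gamma$ of $B$ and has $w(D_0)>\tau$ for all these $w$.*

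*Proof.* Let $\theta$ be maximal with $D|_S\ge\theta B$. Then $\theta<c$, since otherwise $D|_S=cB$. Take $D_0=(D|_S-\theta B)/(c-\theta)$. ∎

In Cases 2–4 we assume $\bar g=y^3$, so that $\Gamma=3L$.

### Case 2: $\Gamma=3L$ and $\bar\ell(L)\ne0$

We may take $\ell=x$. Let $u$ have weights $(1,\frac{s-1}2,s-1)$ in $x,y,z$. Then $u\ge v$, so $u(D)\ge s$.

The surface $S'=\{y_1=0\}$ has initial form $xz$, of weight $s$. Let $S$ be the member of $\mathcal P$ without an $xz$ term. Its initial form contains $y^3$, so the two initial forms are coprime.

We have $e_u(L)=1$. Every other component $\gamma$ of $B$ lies on a plane cubic $x=y^3+z\psi=0$, with $\psi(P)=0$. It meets $\{z=0\}$ only at $P$, and $\operatorname{ord}z\le2\operatorname{ord}y$ on each of its branches. Hence $e_u(\gamma)=\deg\gamma/(s-1)$. This contradicts Lemma 5.1.

### Notation for Cases 3 and 4

In each case we choose $S\in\mathcal P$ with a local equation
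$$zV+\psi y^3=0,\qquad V=\beta y+\beta'z+\delta x^2+\cdots,\qquad\beta\delta\ne0,$$
where $\psi$ has order $0$ or $1$ on $L$.

The Morse lemma with parameter $x$ turns this into $UV'=x^{N}\cdot(\text{unit})$, with $N=6$ or $7$ respectively. Here $U\equiv z$ and $V'\equiv V$ modulo $(z,V,x^2)^2$. The minimal resolution of $P$ has a chain of curves $\Omega_1,\dots,\Omega_{N-1}$. Along $\Omega_j$, the functions $(x,V',U)$ have orders $(1,j,N-j)$. The curve $\tilde L$ meets $\Omega_2$.

For $D_0$ as in Lemma 7.1, put $d_j=\operatorname{ord}_{\Omega_j}D_0$, $d_0=d_N=0$, and $\mu=\operatorname{ord}_LD_0$. The sequence $(d_j)$ is concave, and
$$2d_2\ge d_1+d_3+\mu,\qquad 1\ge d_2+\mu\tilde L^2. \tag{7.2}$$

### Case 3: $\Gamma=3L$, $\bar\ell\ne0$, $\bar\ell(L)=0$ and $\bar\ell'(L)\ne0$

Take $\ell=y$ and $S=\{y_1=0\}$. Eliminating $y_2$ from $zy+hy_2=0$ and using (S1) gives the equation above, with $N=7$.

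Along $\Omega_4$, the functions $(x,y,z)$ have orders $(1,2,3)$. So $D$ has order at least $4$ there, while $B=\{y_2=0\}$ has order $4$. Lemma 7.1 gives $D_0$ with $d_4>4$. By concavity, $d_j>1$ for $1\le j\le6$.

Here $B=4L+C$, where $C$ is a possibly reducible conic. It meets $L$ transversally at $P$ and at one other point $o$. Near $o$ we have $\operatorname{div}z=3L$, so $(L\cdot C)_o=\frac13$.

The order of $B$ along $\Omega_2$ is $6$. So $1=B\cdot L=4\tilde L^2+6+\frac13$, and $\tilde L^2=-\frac43$. Concavity and (7.2) give $d_2\ge\frac12d_4+\mu>2+\mu$, and then $\mu>3$.

Thus the omitted component $\gamma$ is not $L$. It contains exactly $\deg\gamma$ of the two points $P,o$. At each of them, its local intersection with $D_0$ exceeds $1$. This contradicts $D_0\cdot\gamma=\deg\gamma$.

### Case 4: $\Gamma=3L$, $\bar\ell(L)=\bar\ell'(L)=0$, and either $\bar\ell\ne0$ or Type I holds with $\phi\bar\ell'=\bar g$

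If $\bar\ell\neq0$, take $\ell=y$. Let $S=\{y_2=\lambda y_1\}$, where $\lambda$ is chosen so that $\bar\ell'-\lambda\bar\ell=\beta y$ with $\beta\ne0$. In Type I, choose it so that also $\phi=y^2/\beta$. By (S2), $S$ has the equation above, with $\psi=1$ and $N=6$. Near $P$ we have $B=\{z\ell=0\}$.

Each component of $B$ is either a line through $P$, or a smooth conic $\{y=V=0\}$ tangent to $L$ at $P$. Such a conic meets $\Omega_4$. To reach a contradiction, it therefore suffices to find $D_0$ with $d_4>2$ and with $d_j>1$ for $1\le j\le5$.

In Type II, use $\Omega_3$. Along it, $(x,y,z)$ have orders $(1,2,3)$, and $B$ has order $5$. Lemma 7.1 gives $d_3>5$, which suffices by concavity.

In Type I, use $\Omega_1$. Along it, $(x,y,z)$ have orders $(1,1,2)$, the function $z+\phi$ has order at least $3$, and $B$ has order at most $4$. Lemma 7.1 gives $d_1>4$. Adjunction gives $\tilde L^2\ge-2$, and concavity gives $d_3\ge\frac34d_2$. So by (7.2),
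$$\tfrac54d_2>4+\mu\ge4+\tfrac12(d_2-1).$$
Hence $d_2>\frac{14}3$, $d_4>\frac73$ and $d_5>\frac76$, which suffices.

### Case 5: $\bar\ell=0$, outside Case 4

Take $q=z^2$ and $S=\{y_1=0\}$. Then $B=2\Gamma$, and $z^2+hy_2=0$ on $S$. The strict transform of $S$ on $W$ meets $F$ in the curve
$$O=\{z^2=\bar h(z\bar\ell'+\bar g)\}.$$
This curve is integral, by (S1) and Eisenstein's criterion. It avoids the singular point of $W$, and $O^2=-2$.

Let $D_0\sim_{\mathbb Q}H$ be effective and omit a line of $\Gamma$. Put $\nu_0=\operatorname{ord}_OD_0$. Intersecting with that line and with $O$ gives
$$\nu_0\le1,\qquad e(D_0)\le\operatorname{mult}_PD_0=2\nu_0. \tag{7.3}$$

Now let $\Omega$ run over the exceptional curves of the normalized strict transform of $S$ on $Y$. Put
$$w_\Omega=\frac{\operatorname{ord}_\Omega}{\operatorname{ord}_\Omega E},\qquad n_\Omega=-ab\,(\operatorname{ord}_\Omega E)\,(E\cdot\Omega).$$
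The $n_\Omega$ are positive integers. Over a factor $\psi^j$ of the $v$-initial form of $S$, with $\psi$ irreducible, they sum to $j\deg\psi$. Moreover
$$ab\,e(D_0)=\sum_\Omega n_\Omega w_\Omega(D_0),\qquad w_\Omega(D_0)\ge\nu_0,\qquad w_\Omega(D)\ge s. \tag{7.4}$$

Call $\Omega$ *good* if $w_\Omega(y_2)\le s$. Since $y_2=-z^2/h$, this holds whenever $w_\Omega(z)\le(s+1)/2$. We will apply Lemma 7.1 to the good curves, with $\tau=s$.

*Type II.* If $\bar\ell'$ does not vanish on the multiple line, the initial form of $S$ is a multiple of $x^2z$. Otherwise it has weight $6$ and contains $x^3z$, by (S1) and (S2). In both cases, the factors other than $z$ have total degree at least $2$.

The curves above these factors have $w_\Omega(z)=3$, so they are good. Lemma 7.1, (7.3) and (7.4) give $12\nu_0>10+3\nu_0$. This contradicts $\nu_0\le1$.

*Type I.* Put $F_3=\bar g-\phi\bar\ell'$ and $F_4=\phi^2-\bar hF_3$. Then $F_3$ is the weight $3$ part of $-y_2$. The initial form of $S$ is $F_4$, which is nonzero because $O$ is integral.

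A single good curve gives $6\nu_0>4+3\nu_0$, again contradicting $\nu_0\le1$. It remains to find one.

If some root of $F_4$ is not a root of $F_3$, any curve above it is good. So suppose that every root of $F_4$ is a root of $F_3$. Each is then a root of $\phi$ and of $\bar g$, and by (S1) it is not a root of $\bar h$.

Thus $F_4$ has a root, say $y=0$, of multiplicity $i\ge2$, and $y^2\mid F_3$. If possible, choose it so that $y\nmid\bar\ell'$. In that case put $\epsilon=0$, and otherwise put $\epsilon=1$.

If $F_4$ is proportional to $\phi^2$, then $F_3=0$, so $\bar g=\phi\bar\ell'$. Outside Case 4, some root of $\phi$ is then not a root of $\bar\ell'$, and $\epsilon=0$. Hence $\epsilon=1$ implies that $i\ge3$ and that $\phi$ has distinct roots. If $\phi$ has a double root, then $i=4$ and $\epsilon=0$.

Substitute $y=x\eta$ and $z=x^2(x\zeta-\phi)$, evaluating all binary forms at $(1,\eta)$. The equation of $\tilde S$ becomes
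$$F_4+xJ+x^2(\cdots)=0,\qquad J\equiv-(2\phi+\bar h\bar\ell')\zeta+\bar h\,\phi\,\overline{\partial_zg}\pmod{\eta^2}.$$
We have $\operatorname{ord}_\eta J=\epsilon$. For $\epsilon=1$ this uses (S2), which applies because $y^2$ divides $\bar g=F_3+\phi\bar\ell'$.

The Newton polygon over $\mathbb C(\zeta)$ now gives a curve $\Omega$ with $w_\Omega(x)=1$ and $0<w_\Omega(\eta)\le1/(i-\epsilon)$. In every case $w_\Omega(\phi(1,\eta))\le\frac12$. Hence $w_\Omega(z)\le\frac52$, and $\Omega$ is good.

Cases 1–5 cover all possibilities, so $b\ge2$ is impossible. This proves Proposition 4.1 and the Theorem. ∎
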